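# The weights of a real weighted homogeneous singularity are blow-analytic invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Fukui's conjecture in every dimension: the blow-analytic type of a real weighted homogeneous polynomial with an isolated singularity determines its weights. The polynomial need not be convenient or Newton non-degenerate. The homeomorphism need not be semialgebraic, and its Jacobian is unrestricted. The proof constructs a new invariant of arbitrary real analytic germs. We also complete the blow-analytic classification of Brieskorn polynomials, and show that the virtual Poincaré zeta functions do not determine the weights.

## 1. Introduction

### Definitions

A map germ $h:(\mathbb R^d,0)\to(\mathbb R^d,0)$ is *blow-analytic* if $h\circ\tau$ is analytic for some finite composite $\tau$ of blow-ups with smooth nowhere dense centres. Analytic germs $f,g:(\mathbb R^d,0)\to(\mathbb R,0)$ are *blow-analytically equivalent* if $f=g\circ h$ for a homeomorphism germ $h$ such that $h$ and $h^{-1}$ are blow-analytic. The notion is due to Kuo [Ku], and this is the formulation used in [Ab].

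By principalization, allowing blow-ups of arbitrary coherent ideals gives the same class of maps. By [BM], the definition includes every semialgebraic homeomorphism that is arc-analytic together with its inverse. In particular it includes blow-Nash equivalence, which is the arc-analytic equivalence of [Ca1].

Some authors, including [KP1, KP2], allow modifications whose complexification is generically injective but not necessarily proper. In dimension two these are composites of blow-ups [KP2]. In higher dimension I make no claim about modifications that are not dominated by blow-ups.

Fix positive integers $w_1,\dots,w_d,\delta$ and give $x_i$ degree $w_i$. We call an analytic germ $f$ a *semi-weighted homogeneous singularity* if
$$f=f_0+(\text{terms of degree}>\delta),$$
where $f_0$ is weighted homogeneous of degree $\delta$ and its set of **real** critical points is $\{0\}$. The *weights* are $q_i=w_i/\delta$.

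Since $xy$ has weights $(q,1-q)$ for every rational $q\in(0,1)$, a normalization is necessary. The *normalized weights* are obtained by replacing pairs $q,1-q$ by $\frac12,\frac12$ as long as possible. They lie in $(0,\frac12]$ (Lemma 5.1). Weights that already lie in this interval are unchanged.

### Previous results

Fukui [Fu, Conjecture 9.2] conjectured that blow-analytically equivalent weighted homogeneous polynomials with isolated singularities have the same weights; see also [KP1, Question 1]. The following cases were known.

* Abderrahmane [Ab] proved it for $d=2$. This case also follows from the classification of Koike and Parusiński [KP2].
* Fichou and Fukui [FF] proved it for $d=3$, for convenient non-degenerate polynomials, under blow-Nash equivalence.
* Campesato [Ca1] extended their result to all $d$.

The last two results require a pure power of every variable to occur. They also require $h$ to be semialgebraic, with Jacobian bounded away from zero.

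The conjecture was modelled on the topological invariance of the weights in two and three complex variables. According to a recent preprint [Op], that complex statement fails in high dimension.

### New results

**Theorem A.** *Blow-analytically equivalent semi-weighted homogeneous singularities have the same normalized weights, up to order.*

Theorem A follows from an explicit formula. Let $f$ be any nonzero analytic germ with $f(0)=0$. Take a projective log resolution of $f$ over $\operatorname{Spec}\mathbb R\{x\}$ that is an isomorphism off $f=0$. Write $\sum N_iE_i$ for the divisor of $f$, and $E_i^\circ$, $E_{ij}^\circ$ for its open strata of codimension one and two. Let $b$ denote the value at $1$ of the virtual Poincaré polynomial of the part of a stratum above the origin.

For an odd function $\varphi:\mathbb Q/\mathbb Z\to\mathbb Q$, put
$$
W_\varphi(f)=\sum_i b(E_i^\circ)\,\varphi\Big(\frac1{N_i}\Big)
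+\sum_{\substack{i<j\\ \gcd(N_i,N_j)=1}} b(E_{ij}^\circ)\left[\varphi\Big(\frac{N_j^*}{N_i}\Big)+\varphi\Big(\frac{N_i^*}{N_j}\Big)\right].
$$
In a fraction $n^*/m$, the numerator is an inverse of $n$ modulo $m$.

**Theorem B.** *The number $W_\varphi(f)$ is independent of the resolution and is a blow-analytic invariant. If $f$ is a semi-weighted homogeneous singularity, then*
$$W_\varphi(f)=\varphi(q_1)+\dots+\varphi(q_d).$$

For example, the minimal resolution of $x^3+xy^3$ has exceptional curves of multiplicities $3,5,9$, with $b=1,0,-1$. Its double points have multiplicities $(3,9)$, $(5,9)$, $(1,9)$ and $(1,5)$. So
$$W_\varphi=\varphi(\tfrac13)-\varphi(\tfrac19)+\big[\varphi(\tfrac29)+\varphi(\tfrac45)\big]+\varphi(\tfrac19)+\varphi(\tfrac15)=\varphi(\tfrac13)+\varphi(\tfrac29).$$

Koike and Parusiński [KP1] classified Brieskorn polynomials blow-analytically in two variables, and in three variables except for the series $\pm(x^p+y^{kp}+z^{kp})$ with $p$ even. Campesato [Ca2] classified them in all dimensions up to arc-analytic equivalence. We show that his list is also the blow-analytic classification.

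**Theorem C.** *Two polynomials of the form $\sum_{i=1}^d\pm x_i^{k_i}$, with all $k_i\ge2$, are blow-analytically equivalent if and only if*

1. *they have the same exponents, and*
2. *for each even exponent $k$ that is not a multiple of an odd exponent, they have the same number of negative terms of exponent $k$.*

Section 7 gives two polynomials with different weights and identical virtual Poincaré zeta functions. Those zeta functions therefore cannot prove Theorem A, even for blow-Nash equivalence.

Several ideas come from earlier work. Virtual Betti numbers are due to McCrory and Parusiński [MP1]. Fichou [Fi2] specialized them to remove the dependence on the Jacobian in the Nash setting. Lemma 2.1 follows Bittner [Bi]. Relations like (3) occur in the theory of Dedekind symbols [Fh] and in equivariant birational geometry [KPT].

## 2. Additive invariants over rings of analytic functions

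### 2.1 Setting

A *manifold germ* $(M,K)$ is the germ of a real analytic manifold $M$ along a compact set $K$ that is the zero set of an analytic function $\rho$. Let $A=\mathcal O(M,K)$ be the ring of germs of analytic functions along $K$.

The ring $A$ is Noetherian, regular and excellent. Its maximal ideals are the points of $K$, and its completed local rings at these points are those of $M$. See [Fr], [ABR, Chapter VIII] and, for the complexified ring, [AT, Appendix B].

All schemes below are quasi-projective over $A$. We write $X(\mathbb R)$ for the set of points with residue field $\mathbb R$. These all lie above $K$.

If $Y\subset\mathbb P^n_A$ is closed, its equations define an analytic germ $Y^{an}\subset M\times\mathbb{RP}^n$ along the compact set $Y(\mathbb R)$, with the same completed local rings there. If $Y$ is regular, then $Y^{an}$ is a manifold, and a divisor of $Y$ defines a nowhere dense subset of it. If moreover $\rho=0$ on $Y$, then $Y^{an}=Y(\mathbb R)$ is a closed manifold.

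### 2.2 An extension lemma

Fix an $A$-scheme $B$ and an open subscheme $B'$. A *good pair* $(Y,E)$ consists of a regular scheme $Y$, projective over $B$, and a simple normal crossings divisor $E=\bigcup E_i$, such that $Y\setminus E$ maps into $B'$. Put
$$E_I=\bigcap_{i\in I}E_i,\qquad E_I^\circ=E_I\setminus\bigcup_{j\notin I}E_j,\qquad E_\varnothing=Y.$$

An *admissible centre* is a connected, regular, nowhere dense closed subscheme $Z\subset Y$ having simple normal crossings with $E$. Blowing it up gives a good pair $(Y',E')$, where $E'$ is the preimage of $E\cup Z$. If $Z\not\subset E$, then $(Z,E|_Z)$ is also a good pair.

We use two theorems about excellent $\mathbb Q$-schemes.

* **Resolution** [Te]. Every regular $B'$-scheme $U$ is $Y\setminus E$ for some good pair. Given a regular closed subscheme of $U$, one can arrange that its closure is regular and has simple normal crossings with $E$.
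* **Weak factorization** [AT]. Two good pairs with the same $U$ are connected through good pairs by blow-ups and blow-downs with admissible centres contained in the divisors.

For the second statement, dominate both pairs by a third through blow-ups of ideals trivial on $U$, and apply [AT, Theorem 1.2.1]. Simple normal crossings are preserved by [AT, Remark 1.3.4], applied to the trivial group. Compare [NS, Theorem A.1.1].

An invariant $\lambda$ of schemes is *additive* if $\lambda(X)=\lambda(Z)+\lambda(X\setminus Z)$ for every closed $Z\subset X$. It then extends to constructible subsets.

**Lemma 2.1.** *Let $\lambda$ be a $\mathbb Q$-valued isomorphism invariant of good pairs, additive on disjoint unions. Suppose that for every admissible centre*
$$\lambda(Y,E)=\lambda(Y',E')+\lambda(Z,E|_Z),\tag{1}$$
*where the last term is omitted if $Z\subset E$. Then there is a unique additive invariant of $B'$-schemes with $\lambda(Y\setminus E)=\lambda(Y,E)$.*

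*Proof.* By weak factorization, $\lambda(U)$ is well defined for regular $U$. By resolution and (1), it is additive with respect to regular closed subschemes of $U$.

Partition an arbitrary $X$ into regular locally closed subschemes $X_i$ and set $\lambda(X)=\sum\lambda(X_i)$. Any two such partitions have a common refinement by regular pieces, ordered so that each piece is closed in the complement of the earlier ones. Removing these pieces one at a time from each $X_i$ shows that the sum is independent of the partition. Additivity and uniqueness follow. ∎

### 2.3 The total virtual Betti number

Take $B=B'=\operatorname{Spec}A/(\rho)$. For $Y$ regular and projective over $B$, put $\|Y\|=\dim H_*(Y(\mathbb R);\mathbb F_2)$, and define
$$b(Y,E)=\sum_I(-1)^{|I|}\,\|E_I\|.$$

We check (1). Let $E_0$ be the exceptional divisor, and let $E_I'$ be the intersection of the strict transforms of the $E_i$, $i\in I$. Then $E_I'$ is the blow-up of $E_I$ along $E_I\cap Z$, with exceptional divisor $E_I'\cap E_0$. The blow-up formula for the mod 2 homology of closed manifolds [MP1] gives
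$$\|E_I'\|-\|E_I'\cap E_0\|=\|E_I\|-\|E_I\cap Z\|.$$
Take the alternating sum over $I$. If $Z\subset E$, the terms $\|E_I\cap Z\|$ cancel in pairs. Otherwise their alternating sum is $b(Z,E|_Z)$. This proves (1).

For any $A$-scheme $X$, set $b(X)=b(X\cap\{\rho=0\})$. This additive invariant satisfies
$$
\begin{gathered}
b(X)=0\ \text{ if }X(\mathbb R)=\varnothing,\\
b(X\times\mathbb P^{c-1})=c\,b(X),\qquad b(X\times\mathbb A^1)=b(X),\qquad b(X\times\mathbb G_m)=0.
\end{gathered}\tag{2}
$$
The first statement holds because $(Y\setminus E)(\mathbb R)$ is dense in $Y(\mathbb R)$ for a good pair over $A/(\rho)$. The others follow from the Künneth formula and additivity.

For a real algebraic variety $X$, viewed over a point of $K$, we have $b(X)=\beta(X)|_{u=1}$, where $\beta(X)\in\mathbb Z[u]$ is the virtual Poincaré polynomial.

## 3. The invariant $W$

A *symbol* is a function $\omega$ from finite multisets of non-negative integers to $\mathbb Q$ that vanishes except on multisets of one or two positive integers, and satisfies
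$$\omega(m,m)=0,\qquad \omega(m,n)=\omega(m,m+n)+\omega(m+n,n)\tag{3}$$
for $m,n>0$. These identities then also hold when $m$ or $n$ is zero.

We use two families of symbols.

* For odd $\varphi$, put $\omega_\varphi(m)=\varphi(1/m)$. Put $\omega_\varphi(m,n)=\varphi(n^*/m)+\varphi(m^*/n)$ if $m,n$ are coprime, and $0$ otherwise. The first identity in (3) holds because $\varphi(0)=0$. The second holds because the inverses of $m$ and $n$ modulo $m+n$ are opposite.
* For an integer $r\ge1$, put $\omega_r(m)=1$ if $m\mid r$, and let all other values be zero.

Fix a symbol $\omega$, a function $F\in A$, an $A$-scheme $B$ and a locally closed subset $S\subset B$. Let $B'=\{F\ne0\}$, and write $X_S$ for the preimage of $S$ in a $B$-scheme $X$. For a good pair, let $N_i\ge0$ be the order of $F$ along $E_i$, and let $N_I$ be the multiset $(N_i)_{i\in I}$. Define
$$W_S(Y,E)=\sum_I b\big((E_I^\circ)_S\big)\,\omega(N_I).\tag{4}$$

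**Proposition 3.1.** *The function $W_S$ satisfies (1).*

*Proof.* Let $J=\{j:Z\subset E_j\}$, and let $Z$ have codimension $|J|+c$. The order of $F$ along the exceptional divisor is $N_0=\sum_{j\in J}N_j$. The strata off $Z$ are unchanged. It remains to compare, for $I\supset J$, the contribution of $Z_I=(Z\cap E_I^\circ)_S$ with that of its preimage.

This preimage is a Zariski locally trivial bundle with fibre $\mathbb P^{|J|+c-1}$. The strict transforms of the $E_j$, $j\in J$, cut out coordinate hyperplanes $x_j=0$. Those of the $E_i$, $i\in I\setminus J$, contain the whole fibre.

In the fibre, the locus where exactly $k\ge1$ prescribed coordinates $x_j$ are nonzero is $\mathbb G_m^{k-1}\times\mathbb A^c$. The locus where all $x_j$ vanish is $\mathbb P^{c-1}$. By (2), the preimage of $Z_I$ contributes
$$b(Z_I)\Big[\sum_{j\in J}\omega(N_0,N_{I\setminus j})+c\,\omega(N_0,N_I)\Big].$$

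If $J=\varnothing$, then $N_0=0$ and the bracket vanishes. The total lost contribution is $\sum_Ib(Z_I)\,\omega(N_I)=W_S(Z,E|_Z)$, as required.

If $J\ne\varnothing$, we must show that the bracket equals $\omega(N_I)$. Its last term vanishes, since it either has at least three arguments or is $c\,\omega(N_j,N_j)$. If $|J|=1$, the remaining sum is $\omega(N_I)$. If $|I|\ge3$, both it and $\omega(N_I)$ vanish. The only other case is $|I|=|J|=2$, which is (3). ∎

By Lemma 2.1, $W_S$ defines an additive invariant of $B'$-schemes. We extend it to $B$-schemes by discarding the locus $F=0$. Formula (4) shows that $W_S$ is additive in $S$, vanishes if $S(\mathbb R)=\varnothing$, and can be computed over any open neighbourhood of $S$ in $B$.

When $S=B=\operatorname{Spec}A$, we write $W(X;F)$. If $B$ is projective over $A$, then $W_B(X)=W(X;F)$, because good pairs over $B$ are good pairs over $A$.

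For a germ $f\in A=\mathbb R\{x\}$, put $W(f)=W(\operatorname{Spec}A;f)$. We write $W_\varphi(f)$ and $W_r(f)$ for its values on the two families of symbols. The first is the number defined in the introduction, which is therefore independent of the resolution.

## 4. Blow-analytic invariance

The successive centres of a blow-up sequence need not be algebraic over the original ring. We therefore compare $W$ over different rings.

Call a set germ $C\subset(M,K)$ *constructible* if it is a Boolean combination of zero sets of elements of $A$. Thus $C=X^{an}$ for some constructible $X\subset\operatorname{Spec}A$.

**Lemma 4.1.** *The number $W(C;F):=W(X;F)$ depends only on $C\subset(M,K)$ and $F|_C$.*

*Proof.* For independence of $X$, it suffices by additivity to show that $W(U;F)=0$ when $U\subset\{F\neq0\}$ is regular and locally closed and $U^{an}$ is empty. Write $U=Y\setminus E$ for a good pair. Since $Y^{an}\setminus E^{an}$ is dense in $Y^{an}$, we have $Y(\mathbb R)=\varnothing$. So every term of (4) vanishes.

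If $F=F'$ on $C$, we may choose $X$ inside the closed subscheme $F=F'$. The multiplicities in (4) are then the same for both functions. ∎

**Lemma 4.2.** *Let $Q$ be regular and projective over $A$, and let $X\subset Q$ be constructible. Then $X^{an}$ is constructible in the manifold germ $(Q^{an},Q(\mathbb R))$, and*
$$W(X^{an};F)=W(X;F).$$
*The left side is computed over $A'=\mathcal O(Q^{an},Q(\mathbb R))$ and the right side over $A$.*

*Proof.* Embed $Q$ in $\mathbb P^n_A$. Its real points lie in the affine open set where the sum of the squares of the homogeneous coordinates is nonzero. Regular functions on that set define elements of $A'$, so there is a morphism $j:\operatorname{Spec}A'\to Q$. It identifies the closed points of $\operatorname{Spec}A'$ with $Q(\mathbb R)$ and induces isomorphisms of completed local rings there. The germ of $j^{-1}(X)$ is $X^{an}$.

Let $(Y,E)$ be a good pair over $Q$, and let $(\widetilde Y,\widetilde E)$ be its base change by $j$. Every closed point of $\widetilde Y$ lies over a closed point of $\operatorname{Spec}A'$, so it has the same completed local ring as its image in $Y$. Hence $(\widetilde Y,\widetilde E)$ is a good pair over $A'$, with the same real points and the same multiplicities.

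Applied to good pairs over $Q\cap\{\rho=0\}$, this shows that base change by $j$ preserves $b$ for every $Q$-scheme. Formula (4) then shows that it preserves $W$. ∎

**Lemma 4.3.**

(a) *Let $\iota:M'\to M$ be a closed analytic embedding, and put $K'=\iota^{-1}(K)$. If $C\subset(M',K')$ is constructible, then so is $\iota(C)$, and $W(\iota(C);F)=W(C;F\circ\iota)$.*

(b) *Let $\tau:(M,\tau^{-1}(0))\to(\mathbb R^d,0)$ be a finite composite of blow-ups with smooth nowhere dense centres. There is a constructible germ $\Sigma\subset M$ with the following property. For every manifold germ $L$, every constructible $C\subset L\times(\mathbb R^d,0)$ and every analytic $F$ on $L\times(\mathbb R^d,0)$,*
$$W\big((1\times\tau)^{-1}(C)\cap(L\times\Sigma);\ F\circ(1\times\tau)\big)=W(C;F).$$

*Proof.* (a) By Cartan's theorems A and B, $\mathcal O(M',K')$ is the quotient of $A$ by the ideal of $M'$. Apply Lemma 4.2 to its spectrum.

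(b) Consider one blow-up $M_1\to M_0$ in the sequence. It is the analytification of a blow-up $Q\to\operatorname{Spec}\mathcal O(M_0)$ with regular centre. This morphism is an isomorphism off the centre and a Zariski locally trivial projective bundle over it. So $\operatorname{Spec}\mathcal O(M_0)$ has a finite locally closed partition with a section of $Q$ over each piece. Let $\Sigma_1\subset Q$ be the union of the images of these sections.

The base change of $Q$ to $\mathcal O(L\times M_0)$ is regular, with analytification $L\times M_1$. For a constructible subset $X$ of $\operatorname{Spec}\mathcal O(L\times M_0)$, the part of its preimage lying over $\Sigma_1$ is piecewise isomorphic to $X$. Additivity and Lemma 4.2 give the required identity for this blow-up, with $\Sigma_1^{an}$ in place of $\Sigma$.

Now iterate, taking for $\Sigma$ the intersection of the preimages in $M$ of the sets chosen at each step. ∎

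**Theorem 4.4.** *For every symbol, $W(f)$ is a blow-analytic invariant.*

*Proof.* Suppose $f=g\circ h$. Choose blow-up sequences $\tau:M\to\mathbb R^d$ and $\tau':M'\to\mathbb R^d$ such that $h\tau$ and $h^{-1}\tau'$ are analytic. Choose $\Sigma$ and $\Sigma'$ by Lemma 4.3(b), and put
$$G=\{(x,y)\in\Sigma\times\Sigma':h\tau(x)=\tau'(y)\}\subset M\times M'.$$
Let $\Gamma\subset M\times\mathbb R^d$ be the graph of $h\tau|_\Sigma$. Then
$$W(f)=W(\Sigma;f\tau)=W(\Gamma;f\tau\circ\mathrm{pr}_1)=W(G;f\tau\circ\mathrm{pr}_1).$$
The first equality is Lemma 4.3(b) with $L$ a point. The second is Lemma 4.3(a) for the graph embedding of the analytic map $h\tau$. The third is Lemma 4.3(b) for $\tau'$, with $L=M$.

The set $G$ is equally defined by $\tau(x)=h^{-1}\tau'(y)$. By symmetry,
$$W(g)=W(G;g\tau'\circ\mathrm{pr}_2).$$
The functions $f\tau\circ\mathrm{pr}_1$ and $g\tau'\circ\mathrm{pr}_2$ agree on $G$, so Lemma 4.1 gives $W(f)=W(g)$. ∎

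## 5. Recovering the weights

Let $f$ be a semi-weighted homogeneous singularity and let $A=\mathbb R\{x\}$.

**Lemma 5.1.** *All $q_i$ are less than $1$. A weight $q>\frac12$ occurs at most as often as $1-q$.*

*Proof.* The polynomial $f_0$ has no linear term. If $q_i\ge1$, it therefore does not involve $x_i$, and the whole $x_i$-axis is critical. This is excluded.

Let $L$ be the coordinate subspace of the variables of weight $q>\frac12$. The derivative $\partial_jf_0$ has weight $1-q_j\in(0,1)$. Its restriction to $L$ is thus zero unless $q_j=1-q$, in which case it is linear. These linear forms have no common zero on $L\setminus\{0\}$, so there are at least $\dim L$ of them. ∎

### 5.1 The weighted blow-up

Let $\mathbb G_m$ act on $(\mathbb A^d\setminus0)\times\mathbb A^1$, with coordinates $(\xi,t)$ of degrees $(w,-1)$. The quotient maps to $\mathbb A^d$ by $x_i=t^{w_i}\xi_i$. Let $B$ be its base change to $A$.

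The scheme $B$ is projective over $A$ and isomorphic to $\operatorname{Spec}A$ off the origin. Its reduced fibre over the origin is the weighted projective space $\mathbf P=\mathbb P(w)$, which contains all its real points. Hence
$$W(f)=W_{\mathbf P}(B).$$

We can write $f=t^\delta\tilde f$, where $\tilde f\in A\otimes_{\mathbb R[x]}\mathbb R[\xi,t]$ has degree $\delta$ and $\tilde f\equiv f_0(\xi)\pmod t$. Let $V\subset\mathbf P$ be the hypersurface $f_0=0$. Let $\mathbf P_e$ be the locally closed set where $\gcd\{w_i:\xi_i\ne0\}=e$.

The set $\mathbf P_e$ is a union of split torus orbits. By (2), only the coordinate vertices contribute to $b$, so
$$b(\mathbf P_e)=\#\{i:w_i=e\}.\tag{5}$$

**Proposition 5.2.** *Let $S$ be $\mathbf P_e\setminus V$ or $\mathbf P_e\cap V$.*

(a) *For the symbol $\omega_\varphi$, we have $W_S(B)=b(S)\,\varphi(e/\delta)$ in both cases.*

(b) *For the symbol $\omega_r$, we have $W_S(B)=b(S)$ in the first case if $\delta\mid re$. Otherwise $W_S(B)=0$.*

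*Proof.* We show that every $p\in S(\mathbb R)$ has a Zariski neighbourhood $B^\circ$ such that the formulas hold with $S$ replaced by any locally closed $S'\subset S\cap B^\circ$. This suffices: finitely many such neighbourhoods cover $S(\mathbb R)$, and both sides are additive in $S$ and vanish on sets without real points.

**Step 1: a toric model.** Let $I$ be the set of indices of the nonzero coordinates of $p$. Choose a Laurent monomial $\theta$ of degree $e$ in the $\xi_i$, $i\in I$. The chart $\{\xi_i\ne0\text{ for }i\in I\}$ of $B$ is $H/\mu_e$, where $H$ is the slice $\theta=1$.

There is exactly one point $\tilde p\in H$ above $p$. It is real and fixed by $\mu_e$. A regular system of parameters at $\tilde p$ consists of $t$, the $\xi_j$ with $j\notin I$, and $|I|-1$ invariant functions. Each parameter is an eigenfunction of $\mu_e$.

Suppose $p\in V$, and put $y=\tilde f$. Since $\tilde p$ is real, $df_0(\tilde p)\ne0$. This covector annihilates the weighted Euler vector, whereas $d\theta$ does not. So $dy$ and $dt$ are independent on $H$ at $\tilde p$, and we may exchange $y$ for one of the parameters other than $t$.

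In either case we obtain a system of eigenparameters
$$t,\ [y],\ z_1,\dots,z_a,\ v_1,\dots,v_{a'},$$
where $y$ is present only if $p\in V$, the $z_i$ have nontrivial characters, and the $v_i$ are invariant. Let
$$T=\operatorname{Spec}\mathbb R[t,[y],z]^{\mu_e},$$
and let $\psi$ be the induced morphism from a neighbourhood $B^\circ$ of $p$ to the toric variety $T$. Taking invariants in the completed local ring of $H$ gives
$$\widehat{\mathcal O}_{B,p}=\widehat{\mathcal O}_{T,0}[[v]].\tag{6}$$

In this chart, $\mathbf P_e$ is the fixed locus of $\mu_e$ in $\{t=0\}$. So, after shrinking $B^\circ$, we have $\psi^{-1}(0)=S\cap B^\circ$ as sets. We also have $f=(\text{unit})\cdot\psi^*\chi$ for a monomial $\chi$:

* If $p\notin V$, then $e\mid\delta$, the function $\tilde f$ is an invariant unit, and $\chi=(t^e)^{\delta/e}$.
* If $p\in V$, then $\chi=t^\delta y$.

**Step 2: reduction to cones.** By additivity, $W_{S'}(B)$ is the sum of the numbers $W_{S'}(\psi^{-1}O)$ over the torus orbits $O\subset T$ on which $\chi\ne0$.

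For each such orbit, choose a projective toric resolution $Y_O\to\overline O$ and equip it with its full toric boundary. By (6), its pullback by $\psi$ is regular, with simple normal crossings boundary, at all points above $p$. The locus where this fails is closed by excellence, and its image in $B^\circ$ is closed by properness. After shrinking $B^\circ$, the pullback is therefore a good pair over $B^\circ$ with complement $\psi^{-1}O$.

Its strata above $S'$ are the products $S'\times O'$, where $O'$ runs over the orbits of $Y_O$ above $0$. By (2), only the torus fixed points contribute. Thus
$$W_{S'}(\psi^{-1}O)=b(S')\sum_\sigma\omega(N_\sigma).\tag{7}$$
Here $\sigma$ runs over the maximal cones of the fan of $Y_O$, and $N_\sigma$ lists the orders of $\chi$ on the primitive generators of $\sigma$. This list has $\dim O$ entries, so (7) vanishes when $\dim O\ge3$.

**Step 3: the case $p\notin V$.** Exactly one of the orbits $O$ has dimension one. Its closure is $\operatorname{Spec}\mathbb R[t^e]$, and it contributes $b(S')\,\omega(\delta/e)$.

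On a two-dimensional orbit, every order of $\chi$ is divisible by $\delta/e$, which is at least $2$ by Lemma 5.1. Both $\omega_\varphi$ and $\omega_r$ vanish on such pairs. This proves (a) and (b) in this case.

**Step 4: the case $p\in V$.** Now $t$ and $y$ are nonzero on $O$. The only such orbit of dimension at most two has closure $\operatorname{Spec}\mathbb R[t,y]^{\mu_e}$. It has dimension two, which proves (b).

Since $t$ and $y$ have degrees $-1$ and $\delta$, the character lattice of this orbit has basis $\chi=t^\delta y$ and $t^e$. Use the dual coordinates $(N,k)=(\operatorname{ord}\chi,\operatorname{ord}t^e)$. The cone is
$$k\ge0,\qquad N-\delta k/e\ge0.$$
A regular subdivision has primitive generators $(N_j,k_j)$, $0\le j\le\ell$, with
$$\frac{k_0}{N_0}=0,\qquad \frac{k_\ell}{N_\ell}=\frac e\delta,\qquad N_jk_{j+1}-N_{j+1}k_j=1.$$
The last equation shows that $k_{j+1}$ is the inverse of $N_j$ modulo $N_{j+1}$, and that $-k_j$ is the inverse of $N_{j+1}$ modulo $N_j$. Therefore
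$$\omega_\varphi(N_j,N_{j+1})=\varphi\Big(\frac{k_{j+1}}{N_{j+1}}\Big)-\varphi\Big(\frac{k_j}{N_j}\Big).$$
The sum in (7) telescopes to $\varphi(e/\delta)$, which proves (a). ∎

### 5.2 Proofs of Theorems A and B

The two cases of Proposition 5.2(a) have the same coefficient, so the topology of $V$ drops out. By (5),
$$W_\varphi(f)=\sum_e b(\mathbf P_e)\,\varphi(e/\delta)=\sum_{i=1}^d\varphi(q_i).$$
Together with Section 3 and Theorem 4.4, this proves Theorem B.

For rational $q\in(0,\frac12)$, let $\varphi$ be $1$ at $q$, $-1$ at $-q$, and $0$ elsewhere. Then
$$W_\varphi(f)=\#\{i:q_i=q\}-\#\{i:q_i=1-q\}.$$
By Lemma 5.1, this is the multiplicity of $q$ among the normalized weights. These multiplicities are therefore blow-analytic invariants. The multiplicity of $\frac12$ is then determined by $d$. This proves Theorem A. ∎

We also record the other invariant. Put $I_r=\{i:rq_i\in\mathbb Z\}$, and let $V_r\subset V$ be the locus where all coordinates outside $I_r$ vanish. A point of $\mathbf P_e$ is supported in $I_r$ exactly when $\delta\mid re$. So Proposition 5.2(b) and (5) give
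$$W_r(f)=|I_r|-b(V_r).\tag{8}$$

## 6. Proof of Theorem C

By the main theorem of [Ca2], conditions 1 and 2 imply arc-analytic equivalence, and hence blow-analytic equivalence. Conversely, condition 1 is necessary by Theorem A. It remains to recover the signs.

Let $f$ be a Brieskorn polynomial, and let $r$ be an even integer that is not a multiple of an odd exponent of $f$. All exponents dividing $r$ are then even. Let $\nu$ be the number of negative terms whose exponent divides $r$. We show that $\nu$ is invariant. Condition 2 then follows by induction on the exponent.

Put $f^+=f+y_1^2+\dots+y_d^2$. An equivalence $h$ between $f$ and $g$ gives the equivalence $h\times\mathrm{id}$ between $f^+$ and $g^+$. By (8) and Theorem 4.4, it suffices to prove that $b(V_r)=2\nu$ for $f^+$.

The real affine cone over $V_r$ is
$$X=\{(x,y,z):P(x)+|y|^2=|\zeta(z)|^2\}.$$
Here $P$ is a sum of even powers, $z\in\mathbb R^\nu$, and $\zeta(z)=(z_j^{k_j/2})_j\in\mathbb R^\nu\subset\mathbb R^d$. Let $a$ be the total number of variables $x$ and $y$.

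The fibre of $X$ over $z=0$ is the origin. For $z\ne0$, the fibre is the smooth boundary of a compact strictly convex body in $\mathbb R^a$, and it contains the point $(0,\zeta(z))$. Projection from that point is a bijection from the rest of the fibre onto the affine space of directions not orthogonal to $(0,\zeta(z))$.

As $z$ varies, these affine spaces form a Zariski locally trivial bundle, and the projections form a bijection with constructible graph. Such bijections preserve $\beta$ [MP2]. Hence
$$\beta(X\setminus0)=(u^\nu-1)(u^{a-1}+1).$$

On each coordinate torus, $X$ is the product of $\mathbb G_m$ with the corresponding part of $V_r$. So $\beta(X\setminus0)=(u-1)\beta(V_r)$. Dividing by $u-1$ and setting $u=1$ gives $b(V_r)=2\nu$. ∎

## 7. The zeta functions do not determine the weights

For $c\in\{0,1,-1\}$, put
$$a_n^c=u^{-nd}\,\beta\big\{\gamma\in(t\mathbb R[t]/t^{n+1})^d:\ f(\gamma)\equiv ct^n\bmod t^{n+1}\big\},\qquad a_0^0=1.$$
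Fichou's zeta functions [Fi1] are $\sum_{n\ge1}a_n^{\pm1}T^n$ and $\sum_{n\ge1}(a_{n-1}^0-a_n^0)T^n$.

**Proposition 7.1.** *The polynomials*
$$f=x^4-y^4+z^3+v^6,\qquad g=x^{12}+vy^2+z^3+v^6$$
*have the same three zeta functions, but they are not blow-analytically equivalent.*

*Proof.* Both have isolated singularities. Their weights are $(\frac14,\frac14,\frac13,\frac16)$ and $(\frac1{12},\frac5{12},\frac13,\frac16)$, so they are inequivalent by Theorem A.

For any weighted homogeneous polynomial $f$ with an isolated singularity, let $f_{(n)}$ be its restriction to $\mathbb R^{I_n}$, and put $s_n=\sum_i\lfloor nq_i\rfloor$. We claim that
$$
\begin{aligned}
a_n^{\pm1}-a_n^0&=u^{-s_n}\big(\beta\{f_{(n)}=\pm1\}-\beta\{f_{(n)}=0\}\big),\\
a_{n-1}^0-u\,a_n^0&=u^{-s_n}\big(u^{|I_n|}-u\,\beta\{f_{(n)}=0\}\big).
\end{aligned}\tag{9}
$$

Partition the $n$-jets with $\operatorname{ord}f(\gamma)\ge n$ according to $s=\min_i\operatorname{ord}(\gamma_i)/q_i$. If $s\ge n$, the coefficient of $t^n$ in $f(\gamma)$ is $f_{(n)}$ evaluated at the coefficients of $t^{nq_i}$ in the $\gamma_i$. These jets give the right sides of (9).

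If $s<n$, the coefficients of $t^{sq_i}$ form a nonzero vector at which some $\partial_if$ is nonzero. The coefficient of $t^{\,n-s(1-q_i)}$ in $\gamma_i$ then enters the coefficient of $t^n$ in $f(\gamma)$ linearly, with nonzero slope. It affects neither that vector nor the lower coefficients of $f(\gamma)$. So these jets are piecewise a product with the line of values $c$, and they cancel on the left sides. This proves (9).

The left sides of (9) determine the zeta functions recursively, so it suffices to compare the right sides for $f$ and $g$.

If $3\mid n$, both restrictions contain $z^3$. Each of their fibres projects bijectively onto $\mathbb R^{|I_n|-1}$, so all right sides vanish.

If $3\nmid n$, then $I_n=\varnothing$ for $g$, and the right sides are $-u^{-s_n}$ and $(1-u)u^{-s_n}$. The same holds for $f$ unless $4\mid n$. In that case $f_{(n)}=x^4-y^4$, whose fibres over $\pm1$ and $0$ have $\beta=u-1$ and $2u-1$, so both expressions acquire a factor $u$.

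It remains to check that, for $3\nmid n$,
$$\Big\lfloor\frac n{12}\Big\rfloor+\Big\lfloor\frac{5n}{12}\Big\rfloor=
\begin{cases}2\lfloor n/4\rfloor-1&\text{if }4\mid n,\\ 2\lfloor n/4\rfloor&\text{otherwise.}\end{cases}$$
For $n=1,2,4,5,7,8,10,11$, both sides are $0,0,1,2,2,3,4,4$. Both increase by $6$ when $n$ increases by $12$. ∎
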